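\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\title{Factor sequences and positivity of quiver coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper proves the Buch--Fulton conjecture on quiver coefficients in the generality in which it was posed \cite{BF}, together with the two stronger conjectures of Buch \cite{B1}.

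Consider maps of vector bundles $E_0\to E_1\to\dots\to E_n$ on a smooth complex variety. Let $r=(r_{ij})$ be the ranks of the compositions in some sequence of linear maps, with $r_{ii}=\rank E_i$. Let $\Omega_r$ be the locus where $E_i\to E_j$ has rank at most $r_{ij}$ for all $i<j$. Buch and Fulton showed that if $\Omega_r$ has the expected codimension, then
\[
[\Omega_r]=\sum_\mu c_\mu(r)\,s_{\mu_1}(E_1-E_0)\cdots s_{\mu_n}(E_n-E_{n-1}).
\]
The \emph{quiver coefficients} $c_\mu(r)$ come from a recursion that involves signs. The ranks determine a triangular array of rectangles, and a suitable filling of these is called a \emph{tableau diagram}. The conjecture says that, for every tableau diagram, $c_\mu(r)$ is the number of \emph{factor sequences} of shape $\mu$. These are the sequences of tableaux produced from the diagram by repeated factorization and multiplication.

Buch \cite{B1} proved this for a class of diagrams that includes all those with $n\le3$. He extended the conjecture to paths through the diagram, and he reduced the extension to a second conjecture, that an involution of Fomin preserves factor sequences. Knutson, Miller and Shimozono \cite{KMS} proved the formula for all $r$ and one particular tableau diagram for each $r$; see \cite[\S1.3]{BKSTY} for this distinction. Their proof uses degenerations of quiver loci and the theory of peelable tableaux. Analogous formulas, again for one particular diagram and with a different multiplication of tableaux, were found in \cite{B3,BKSTY}. As far as we know, the conjecture for arbitrary tableau diagrams and the two conjectures of Buch have remained open.

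Our main result is that all three statements are true (Theorems \ref{thm_strong} and \ref{thm_main}). The proof uses only tableau combinatorics and is independent of \cite{KMS}. We also construct an explicit shape-preserving bijection between the factor sequences of any two fillings of the same rectangles (Theorem \ref{thm_bij}).

We then turn to positivity for other quivers. In \cite{B4}, Buch defined quiver coefficients for every invariant subvariety in a space of representations of a quiver without oriented cycles. He conjectured that they are non-negative in cohomology, that they alternate in sign in $K$-theory when the subvariety has rational singularities, and that only finitely many are non-zero. We prove the first statement over any field and the second over $\C$. The third is false in general, but we prove it over $\C$ when the singularities are rational (Theorem \ref{thm_quiver} and Example \ref{ex_quartic}).

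Section \ref{sec_def} recalls the definitions. Section \ref{sec_crit} contains the central step, a criterion for moving columns from one tableau of a factor sequence to the preceding one. In Section \ref{sec_fomin} we find a matching invariant of Fomin's involution, and in Section \ref{sec_proof} we deduce the conjectures. The bijection is constructed in Section \ref{sec_bij}. Section \ref{sec_quiver} treats general quivers and can be read on its own. Results of \cite{B1} are numbered as in its arXiv version.

\section{Description of the conjectured formula}
\label{sec_def}

The definitions in this section are from \cite{BF,B1}. Tableaux are semistandard, $\sh(A)$ is the shape of $A$, and $AB$ is the product in the plactic monoid \cite{F}. Let $\Lambda$ be the ring of symmetric functions. For a sequence of integers $I$ put $s_I=\det(h_{I_p+q-p})\in\Lambda$.

A \emph{rectangle diagram} consists of integers $a_{ij},b_{ij}\ge0$ for $0\le i<j\le n$ such that
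\[
a_{i,j+1}\le a_{ij}\qquad\text{and}\qquad b_{i-1,j}\le b_{ij}.
\]
Rank conditions give the diagram $a_{ij}=r_{i+1,j}-r_{ij}$, $b_{ij}=r_{i,j-1}-r_{ij}$, but we do not assume that our diagram arises in this way. A \emph{tableau diagram} assigns to each $(i,j)$ a rectangular tableau $T_{ij}$, possibly empty, with $a_{ij}$ rows and $b_{ij}$ columns. The entries of $T_{kl}$ must exceed those of $T_{ij}$ whenever $k\le i<j\le l$ and $(k,l)\ne(i,j)$.

A \emph{path} runs from $(0,0)$ to $(n,n)$ through vertices $(i,j)$ with $0\le i\le j\le n$. It may use down steps $(i,j-1)\to(i,j)$, up steps $(i,j)\to(i+1,j)$, and horizontal steps $(i,j-1)\to(i+1,j)$. A \emph{peak} is an up step followed by a down step. A \emph{valley at $(i,j)$} is a down step to $(i,j)$ followed by an up step. The \emph{lowest path} goes down to $(0,n)$ and then up. Any other path $\gamma$ can be \emph{lowered} to a path $\gamma'$ in at least one of two ways.

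\smallskip
Case 1: a peak of $\gamma$ is replaced by a horizontal step.

Case 2: a horizontal step $(i,j-1)\to(i+1,j)$ is replaced by a valley at $(i,j)$.
\smallskip

Whenever a valley at $(i,j)$ is under discussion, we write $T=T_{ij}$, $a=a_{ij}$ and $b=b_{ij}$.

A path $\gamma$ with $\ell$ steps has an element $P_\gamma\in\Lambda^{\otimes\ell}$ and a set of \emph{factor sequences}, which are labelings of its steps by tableaux. For the lowest path, $P_\gamma=1\otimes\dots\otimes1$ and the only factor sequence is $(\emptyset,\dots,\emptyset)$.

In Case 1, $P_\gamma$ comes from $P_{\gamma'}$ by the substitution $s_\mu\mapsto\sum c^\mu_{\sigma\tau}s_\sigma\otimes s_\tau$ at the horizontal step, where $c^\mu_{\sigma\tau}$ is the Littlewood--Richardson coefficient. A labeling $(\dots,P,Q,\dots)$ is a factor sequence for $\gamma$ if and only if $(\dots,PQ,\dots)$ is one for $\gamma'$.

In Case 2, $P_\gamma$ comes from $P_{\gamma'}$ by the substitution
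\begin{equation}\label{eq_subst}
s_\tau\otimes s_\sigma\mapsto
\begin{cases}
s_{(b+\sigma_1,\dots,b+\sigma_a,\tau_1,\tau_2,\dots)}&\text{if $\sigma$ has at most $a$ rows,}\\
0&\text{otherwise}
\end{cases}
\end{equation}
at the valley. The factor sequences for $\gamma$ are the labelings $(\dots,XTY,\dots)$ for which $(\dots,X,Y,\dots)$ is a factor sequence for $\gamma'$.

Different lowerings of a path involve disjoint steps and commute, so these definitions do not depend on any choices. Write
\[
P_\gamma=\sum_\mu c_\mu(\gamma)\,s_{\mu_1}\otimes\dots\otimes s_{\mu_\ell}.
\]
Conjecture 1A of \cite{B1} asserts that $c_\mu(\gamma)$ counts the factor sequences for $\gamma$ with shapes $\mu_1,\dots,\mu_\ell$. If the diagram comes from rank conditions and all steps are horizontal, then $c_\mu(\gamma)=c_\mu(r)$, and this is the Buch--Fulton conjecture.

We record three direct consequences of the definition. Let $(X,Y)$ be the labels of a valley at $(i,j)$ in a factor sequence.

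\begin{itemize}
\item[(V1)] If $i=0$ then $X$ is empty, and if $j=n$ then $Y$ is empty.
\item[(V2)] The entries of $X$ and $Y$ come from tableaux $T_{kl}$ with $k\le i$, $l\ge j$ and $(k,l)\ne(i,j)$. They therefore exceed the entries of $T$.
\item[(V3)] To show that a given change of $(X,Y)$ preserves factor sequences, we may first lower the path as far as possible without touching the valley. The valley is then preceded by an up step if $i>0$, and followed by a down step if $j<n$.
\end{itemize}

\section{A criterion for moving columns}
\label{sec_crit}

Let $A_{\le k}$ be the tableau formed by the first $k$ columns of $A$, and $A_{>k}$ the tableau formed by the other columns. Define $A^{\le k}$ and $A^{>k}$ in the same way with rows. Then $A=A_{\le k}A_{>k}=A^{>k}A^{\le k}$.

\begin{thm}\label{thm_crit}
Let $(\dots,X,Y,\dots)$ be a labeling of a path by tableaux, where $X$ and $Y$ label a valley. It is a factor sequence if and only if
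\[
(\dots,\;X_{\le b+1},\;X_{>b+1}Y,\;\dots)
\]
is a factor sequence.
\end{thm}

The ``only if'' part is due to Buch, and the converse is what is new. We need two lemmas on column insertion. Recall that a letter $x$ inserted into a column bumps the smallest entry that is at least $x$, and is placed at the bottom if there is none.

\begin{lemma}\label{lem_cut}
Let $A$ and $B$ be tableaux.
\begin{itemize}
\item[(i)] We have $(AB)_{\le k}=(AB_{\le k})_{\le k}$ and $(AB)_{>k}=(AB_{\le k})_{>k}B_{>k}$.
\item[(ii)] Let $T$ be a rectangular tableau with $a$ rows and $b$ columns, whose entries are smaller than those of $A$. Then $(AT)_{\le b}=A_{\le b}T$ and $(AT)_{>b}=A_{>b}$.
\end{itemize}
The same statements hold for rows, with all products reversed and $a$ in place of $b$.
\end{lemma}
\begin{proof}
When $A$ is column inserted into $B$, neither the first $k$ columns nor the letters bumped out of them depend on $B_{>k}$. Those letters are then inserted into $B_{>k}$. This gives (i). In (ii) no entry of $T$ is ever bumped, so $AT$ is obtained by putting the columns of $T$ on top of the first $b$ columns of $A$. Row insertion gives the last assertion.
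\end{proof}

\begin{lemma}\label{lem_shift}
Let $U$ be a tableau with first column $C$, and put $N=U_{>1}$. If $H$ is a tableau with at most $k$ columns, then
\[
(UH)_{\le k+1}=C\,(NH)_{\le k}\qquad\text{and}\qquad (UH)_{>k+1}=(NH)_{>k}.
\]
\end{lemma}
\begin{proof}
Let $C_1,\dots,C_m$ be the columns of $U$. Insert $C_m,\dots,C_1$ in this order into a single column, each from top to bottom, and let $C'_t$ consist of the letters bumped by $C_t$. We claim that $C'_1,\dots,C'_m$ are again the columns of a tableau, where empty columns are allowed at the end.

Let $C_t=(x_1<\dots<x_p)$ and $C_{t+1}=(y_1<\dots<y_q)$, so that $p\ge q$ and $x_s\le y_s$. Each $y_s$ lands strictly below $y_{s-1}$. Hence all the $y_s$ are present after $C_{t+1}$ has been inserted, those that bump are $y_1,\dots,y_{q'}$ for some $q'\le q$, and the bumped letters satisfy $y'_1<\dots<y'_{q'}$ and $y_s\le y'_s$. Now insert $C_t$. By induction on $s\le q$, the letter $x_s$ bumps a letter $x'_s\le y_s$. Indeed, the letters bumped by $x_1,\dots,x_{s-1}$ are smaller than $y_s$, so $y_s$ is still in the column. Thus $C'_t$ has at least $q'$ letters and $x'_s\le y'_s$ for $s\le q'$. This proves the claim.

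Apply the claim to the $k$ columns of $H$ in turn, some of which may be empty. The letters that leave column $k$ during the insertion of $C_t$ form a column $C^*_t$, and $C^*_1,\dots,C^*_m$ are the columns of a tableau. This tableau is $(UH)_{>k}$. In the same way $(NH)_{>k}$ has columns $C^*_2,\dots,C^*_m$, while $C\,(NH)_{\le k}$ consists of $(UH)_{\le k}$ followed by $C^*_1$.
\end{proof}

Say that a tableau $W$ \emph{starts with} $T$ if $T$ occupies its upper left corner and all other entries of $W$ exceed those of $T$. This is no condition when $T$ is empty. Such a tableau has two distinguished factorizations $W=XTY$ in which the entries of $X$ and $Y$ exceed those of $T$. The \emph{vertical factorization} $(X,Y)$ is given by $XT=W_{\le b}$ and $Y=W_{>b}$. The \emph{horizontal factorization}, called canonical in \cite{B1}, is given by $X=W^{>a}$ and $TY=W^{\le a}$.

For any pair $(X,Y)$ whose entries exceed those of $T$, define the \emph{column move} and the \emph{row move} by
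\[
(X,Y)\mapsto(X_{\le b},\,X_{>b}Y)\qquad\text{and}\qquad (X,Y)\mapsto(XY^{>a},\,Y^{\le a}).
\]
Both preserve $W=XTY$, by Lemma \ref{lem_cut}(ii). If $Y$ has at most $a$ rows, then $(TY)_{\le b}=T$ and $(TY)_{>b}=Y$, so Lemma \ref{lem_cut} gives $W_{\le b}=X_{\le b}T$ and $W_{>b}=X_{>b}Y$. Therefore a row move followed by a column move always yields the vertical factorization of $W$. Symmetrically, the opposite order yields the horizontal factorization.

The next result is contained in \cite[Proposition 1 and its Corollary]{B1}. We give Buch's argument, because its construction will be used twice more.

\begin{prop}[Buch]\label{prop_moves}
A factor sequence with labels $(X,Y)$ at a valley remains a factor sequence when $(X,Y)$ is replaced by
\begin{itemize}
\item[(a)] $(X_{\le m},X_{>m}Y)$ with $m\ge b$, or $(XY^{>m},Y^{\le m})$ with $m\ge a$;
\item[(b)] the vertical or the horizontal factorization of $XTY$.
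\end{itemize}
\end{prop}
\begin{proof}
Let the valley be at $(i,j)$. We use descending induction on $j-i$. We have just seen that (a) implies (b), and the two halves of (a) are symmetric. So put $X_0=X_{\le m}$ and $N=X_{>m}$, and assume that $N$ is not empty.

By (V1) we have $i>0$, and by (V3) we may assume that the valley is preceded by an up step, with label $P$. Lower this peak twice, to a valley at $(i-1,j)$. Put $T_1=T_{i-1,j}$ and $b_1=b_{i-1,j}$. By induction, the vertical factorization $PX=X_1T_1Y_1$ gives a factor sequence. Since $b_1\le b\le m$, Lemma \ref{lem_cut}(i) shows that
\begin{equation}\label{eq_Z}
X_1T_1=(PX_0)_{\le b_1}\quad\text{and}\quad Y_1=ZN,\qquad\text{where } Z=(PX_0)_{>b_1}.
\end{equation}
In particular $Y_1$ is not empty, so $j<n$. We may then assume that the original valley is followed by a down step, with label $S$. Lower this peak twice as well. Put $T_2=T_{i,j+1}$, and let $YS=X_2T_2Y_2$ be the vertical factorization.

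We have reached a path $\delta$ with valleys at $(i-1,j)$ and $(i,j+1)$ and a peak between them. By induction $(\dots,X_1,ZN,X_2,Y_2,\dots)$ is a factor sequence for $\delta$. At a peak only the product of the two labels matters, so
\begin{equation}\label{eq_moved}
(\dots,X_1,Z,NX_2,Y_2,\dots)
\end{equation}
is one as well. Raising the path again, we obtain first the factor sequence $(\dots,PX_0,NYS,\dots)$ and then $(\dots,P,X_0,NY,S,\dots)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_crit}]
Proposition \ref{prop_moves}(a) gives one implication. We prove the other by descending induction on $j-i$, where the valley is at $(i,j)$. Write $X=X_0CN$, where $X_0=X_{\le b}$, $C$ is column $b+1$, and $N=X_{>b+1}$. Suppose that $(\dots,X_0C,NY,\dots)$ is a factor sequence. We may assume that $N$ is not empty. Then $C$ is not empty either, so $i>0$ and $j<n$. By (V3) we may take the sequence to be
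\[
(\dots,P,\,X_0C,\,NY,\,S,\dots),
\]
where $P$ labels an up step and $S$ a down step.

Apply the construction from the proof of Proposition \ref{prop_moves} to this sequence, with $m=b$. In place of \eqref{eq_moved} it gives a factor sequence
\begin{equation}\label{eq_C}
(\dots,X_1,Z,CX_2,Y_2,\dots)
\end{equation}
for $\delta$, where $X_1T_1Z=PX_0$ and $(X_2,Y_2)$ is the vertical factorization of $NYS$.

By (V2) at the valley $(i,j+1)$, the entries of $C$ exceed those of $T_2$. So do the entries of $N$, since none of them is smaller than the top entry of $C$. Deleting all letters above a given bound is a homomorphism of the plactic monoid. As $NYS$ starts with $T_2$, it follows that $YS$ starts with $T_2$. Let $YS=X_3T_2Y_3$ be its vertical factorization, and put $k=b_{i,j+1}$. Then $X_3$ has at most $k$ columns, and Lemma \ref{lem_cut} gives
\[
(NYS)_{\le k}=(NX_3)_{\le k}\,T_2,\qquad (NYS)_{>k}=(NX_3)_{>k}\,Y_3.
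\]
Thus $X_2=(NX_3)_{\le k}$ and $Y_2=(NX_3)_{>k}Y_3$. Put $V=CNX_3$. Lemma \ref{lem_shift}, with $U=X_{>b}$ and $H=X_3$, now says that
\[
(CX_2,\,Y_2)=(V_{\le k+1},\,V_{>k+1}Y_3).
\]
We may therefore apply the induction hypothesis to \eqref{eq_C} at the valley $(i,j+1)$. It shows that $(\dots,X_1,Z,CNX_3,Y_3,\dots)$ is a factor sequence for $\delta$. Moving $CN$ across the peak gives the factor sequence $(\dots,X_1,ZCN,X_3,Y_3,\dots)$. Since $X_1T_1ZCN=PX$ and $X_3T_2Y_3=YS$, raising the path gives $(\dots,PX,YS,\dots)$ and then $(\dots,P,X,Y,S,\dots)$.
\end{proof}

\begin{example}\label{ex_cancel}
The tableaux $X_{\le b+1}$ and $XTY$ do not suffice to recognize a factor sequence. Let $n=4$. Take $a_{ij}=1$ for $i\le1$, take $b_{ij}=1$ for $j\ge3$ and $(i,j)\ne(0,4)$, and let all other side lengths be zero. Fill the three boxes by $T_{13}=1$, $T_{03}=2$ and $T_{14}=3$. On the lowest path with a valley at $(1,2)$, let all labels outside the valley be empty. Then $(X,Y)=(2,\,1\cdot3)$ gives a factor sequence and $(2,\,3\cdot1)$ does not, although $2\cdot1\cdot3=2\cdot3\cdot1$.
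\end{example}

\section{An invariant of Fomin's involution}
\label{sec_fomin}

We recall the involution from \cite[\S4]{B1}. A \emph{diagram} is a finite sequence of weakly increasing rows, left justified and possibly empty. A \emph{violation} is a box below the top row that does not have a strictly smaller entry directly above it. The \emph{product} of a diagram is the product of its rows from bottom to top. Put $S(D)=s_I$, where $I$ lists the row lengths of $D$.

Suppose that $A^*$ and $B^*F$ are rows, that $|A^*|\le|B^*|$, and that each letter of $A^*$ is smaller than the letter of $B^*$ in the same position. Row inserting $A^*$ into $B^*F$ bumps exactly the first $|A^*|$ letters of $B^*$, so
\begin{equation}\label{eq_comm}
B^*FA^*=B^*A^*F.
\end{equation}

Consider two consecutive rows of a diagram, the lower of which contains a violation. Write the upper row as $AE$ and the lower as $BxF$, where $x$ is the leftmost violation in the lower row and $|A|=|B|$. All letters of $E$ and $F$ are at least $x$. By the Pieri rule there are unique rows $E'$ and $F'$ with
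\[
F'E'=FE,\qquad |F'|=|E|,\qquad |E'|=|F|.
\]
The \emph{exchange} replaces the two rows by $AE'$ and $BxF'$. By \eqref{eq_comm} it preserves their product, and it changes their lengths from $(p,q)$ to $(q-1,p+1)$. These properties characterize the exchange operation of \cite[Lemma 6]{B1}. An exchange changes the sign of $S(D)$.

Fix $a\ge1$. A pair of tableaux $(Q,P)$ in which $P$ has at most $a$ rows is identified with the diagram $D$ that has $P$ in its first $a$ rows and $Q$ underneath. Let $\PP_a$ be the set of pairs for which $D$ is not a tableau and $S(D)\ne0$. Order the violations by column index minus row index, and break ties by row index.

Fomin's algorithm first exchanges rows $a$ and $a+1$. As long as there is a violation outside row $a+1$, it exchanges the row of the smallest such violation with the row above, and then exchanges rows $a$ and $a+1$ again. By \cite[Lemma 5]{B1} and its proof, this defines an involution of $\PP_a$, computed by an odd number of exchanges.

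It is shown there that the involution preserves $QP$ and the first column of $Q$. In view of Example \ref{ex_cancel}, we need a finer invariant.

\begin{lemma}\label{lem_inv}
If a sequence of exchanges takes $(Q,P)$ to $(Q',P')$, then
\[
Q'_{\le1}=Q_{\le1}\qquad\text{and}\qquad Q'_{>1}P'=Q_{>1}P.
\]
\end{lemma}
\begin{proof}
Mark the boxes in the first column of $Q$. We show that each exchange leaves the marked boxes in place and preserves the product of the unmarked letters. The rows below the last marked box are empty, so they never take part. An exchange within the first $a$ rows clearly has both properties.

For any other exchange, write the rows as $AE$ and $BxF$ as above. The first box of $Bx$ is marked. If the upper row also has a marked box, then $A$ is not empty, because the marked letters increase strictly. So the marked boxes of the two rows lie in $A$ and $Bx$, and they do not change. Let $A^*$ and $B^*$ be $A$ and $Bx$ with the marked boxes removed. Then $|A^*|\le|B^*|$, and each letter of $A^*$ is smaller than the letter of $B^*$ in the same position. By \eqref{eq_comm},
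\[
(B^*F)(A^*E)=B^*A^*FE=B^*A^*F'E'=(B^*F')(A^*E').\qedhere
\]
\end{proof}

\section{Proof of the conjectures}
\label{sec_proof}

Let $(X,Y)$ label a valley in a factor sequence, and suppose that $Y$ has at most $a$ rows. Let $D(X,Y)$ be the diagram with $TY$ in its first $a$ rows and $X$ underneath. The pair \emph{fits around} $T$ if this diagram is a tableau, that is, if $(X,Y)$ is the horizontal factorization of $XTY$.

Suppose that the pair does not fit and that $S(D(X,Y))\ne0$. Then $a\ge1$ and $(X_{>b},Y)\in\PP_a$. Let $(Q',Y')$ be its image under Fomin's involution, and put $X'=X_{\le b}Q'$. Since $Q'$ and $X_{>b}$ have the same first column, $X'$ is $X_{\le b}$ with $Q'$ attached on the right. Hence $S(D(X',Y'))=-S(D(X,Y))$, and $(X',Y')$ does not fit around $T$. The following statement is Conjecture 2 of \cite{B1}.

\begin{thm}\label{thm_strong}
In this situation $(\dots,X',Y',\dots)$ is a factor sequence.
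\end{thm}
\begin{proof}
Lemma \ref{lem_inv} gives $X'_{\le b+1}=X_{\le b+1}$ and $X'_{>b+1}Y'=X_{>b+1}Y$. Now apply Theorem \ref{thm_crit} to both labelings.
\end{proof}

The order of the exchanges plays no role here, so the theorem also holds for the variants of the involution described at the end of \cite[\S4]{B1}.

\begin{thm}\label{thm_main}
For every rectangle diagram, every tableau diagram filling it, and every path $\gamma$, we have
\[
P_\gamma=\sum s_{\sh(W_1)}\otimes\dots\otimes s_{\sh(W_\ell)},
\]
summed over the factor sequences $(W_1,\dots,W_\ell)$ for $\gamma$. In particular, $c_\mu(r)$ is the number of factor sequences of shape $\mu$ for any tableau diagram for $r$.
\end{thm}
\begin{proof}
This follows from Theorem \ref{thm_strong} by Buch's reduction \cite[Theorem 2]{B1}, which we recall. The identity is trivial for the lowest path. Assume that it holds for a lowering $\gamma'$ of $\gamma$. In Case 1 it follows for $\gamma$, because a tableau of shape $\mu$ has exactly $c^\mu_{\sigma\tau}$ factorizations with shapes $(\sigma,\tau)$ \cite[\S5.1]{F}.

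In Case 2, \eqref{eq_subst} expresses $P_\gamma$ as a sum over the factor sequences $(\dots,X,Y,\dots)$ for $\gamma'$ in which $Y$ has at most $a$ rows. The valley contributes the tensor factor $S(D(X,Y))$. By Theorem \ref{thm_strong}, the non-zero terms for which $(X,Y)$ does not fit around $T$ cancel in pairs. By Proposition \ref{prop_moves}(b), the terms for which it fits correspond bijectively to the factor sequences $(\dots,XTY,\dots)$ for $\gamma$. For these terms $D(X,Y)=XTY$.
\end{proof}

\section{Changing the tableau diagram}
\label{sec_bij}

Theorem \ref{thm_main} shows that the number of factor sequences of each shape does not depend on the filling. We now give a bijective proof of this fact that involves no cancellation.

Two tuples of tableaux are \emph{dual equivalent}, written $\approx$, if corresponding tableaux have the same shape and the concatenations of their row words have the same recording tableau. We use the following standard facts; see \cite{H} and \cite[\S5.1 and \S A.3]{F}.

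\begin{itemize}
\item[(D1)] We have $(\dots,A,B,\dots)\approx(\dots,A',B',\dots)$ if and only if both $(A,B)\approx(A',B')$ and $(\dots,AB,\dots)\approx(\dots,A'B',\dots)$.
\item[(D2)] If $U'$ has the same shape as $AB$, then there is exactly one factorization $U'=A'B'$ with $(A,B)\approx(A',B')$.
\item[(D3)] The pairs with shapes $(\sigma,\tau)$ whose product has shape $\mu$ form $c^\mu_{\sigma\tau}$ classes. In particular they form one class if $\mu$ is obtained by adding the row lengths, or the column lengths, of $\sigma$ and $\tau$.
\end{itemize}

Let $\{T_{ij}\}$ and $\{T'_{ij}\}$ fill the same rectangle diagram. We define a relation $\sim$ between their factor sequences. The two sequences for the lowest path are related. In Case 1 we put $(\dots,P,Q,\dots)\sim(\dots,P',Q',\dots)$ if
\[
(P,Q)\approx(P',Q')\qquad\text{and}\qquad(\dots,PQ,\dots)\sim(\dots,P'Q',\dots).
\]
In Case 2 the related pairs are those of the form $(\dots,XTY,\dots)\sim(\dots,X'T'Y',\dots)$ with $(\dots,X,Y,\dots)\sim(\dots,X',Y',\dots)$. As before, the choice of lowering is irrelevant, and the analogue of (V3) holds. Related sequences have the same shapes on all up and down steps.

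\begin{thm}\label{thm_bij}
For every path, $\sim$ is the graph of a shape-preserving bijection between the factor sequences for $\{T_{ij}\}$ and those for $\{T'_{ij}\}$.
\end{thm}

We derive this from the following lemma.

\begin{lemma}\label{lem_dual}
Suppose that $(\dots,X,Y,\dots)\sim(\dots,X',Y',\dots)$, where the displayed tableaux label a valley. Then $(X,T,Y)\approx(X',T',Y')$. The sequences remain related if both pairs are replaced by the vertical factorizations of $XTY$ and $X'T'Y'$, or both by the horizontal factorizations.
\end{lemma}
\begin{proof}
We use descending induction on $j-i$, where the valley is at $(i,j)$. Every construction is carried out on both sequences, and a tuple is called \emph{matched} if it is dual equivalent to its primed counterpart. We use (D1) without comment.

Put $X_0=X_{\le b}$ and $N=X_{>b}$. We claim that the sequences remain related after a column move, and that $(N,Y)$ is matched. This is clear if $N$ is empty. Otherwise we use the construction and notation from the proof of Proposition \ref{prop_moves}, with $m=b$. By induction, the sequence $(\dots,X_1,ZN,X_2,Y_2,\dots)$ for $\delta$ is related to its counterpart. The pairs $(P,X)$, $(Y,S)$ and $(ZN,X_2)$ are matched, since they label peaks.

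By (D3) the pair $(X_0,N)$ is matched. Hence so are $(P,X_0,N)$, $(P,X_0)$ and $(PX_0,N)$. By \eqref{eq_Z} and (D3) the pair $(X_1T_1,Z)$ is matched, and its product is $PX_0$. We find in turn that
\[
(X_1T_1,Z,N),\quad (Z,N),\quad (Z,N,X_2),\quad (N,X_2),\quad (Z,NX_2)
\]
are matched. The last of these shows that \eqref{eq_moved} is related to its counterpart. By induction $(NX_2,T_2,Y_2)$ is matched, and we find in turn that
\[
(N,X_2,T_2,Y_2),\quad (N,YS),\quad (N,Y,S),\quad (N,Y),\quad (NY,S)
\]
are matched. Raising the valleys of \eqref{eq_moved} shows that $(\dots,PX_0,NYS,\dots)$ is related to its counterpart. Since $(P,X_0)$ and $(NY,S)$ are matched, the same is true of $(\dots,P,X_0,NY,S,\dots)$. This proves the claim.

Suppose next that $(X_0,T,NY)$ is matched. By the claim, $(X_0,T,N,Y)$ is matched, and hence so is $(XT,Y)$, because $X_0TN=XT$. The pair $(X,T)$ is matched by (D3), since column lengths add in this product. So $(X,T,Y)$ is matched.

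We have shown that a column move preserves $\sim$, and that $(X,T,Y)$ is matched if it becomes matched after the move. The symmetric argument, with horizontal factorizations, proves the same for row moves. Two moves lead to the vertical or to the horizontal factorization, which proves the second assertion. It also reduces the first assertion to the case of vertical factorizations. In that case $(X,T)$ and $(XT,Y)$ are matched by (D3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bij}]
By symmetry it is enough to show that each factor sequence is related to exactly one sequence, and that this has the same shapes. We use induction on the path. Case 1 follows from (D2). In Case 2 a related sequence exists by induction, and it has the same shapes by the first assertion of Lemma \ref{lem_dual}. By the second assertion, if $(\dots,W,\dots)\sim(\dots,W',\dots)$, then the vertical factorizations of $W$ and $W'$ give related sequences for $\gamma'$. This proves uniqueness.
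\end{proof}

For the horizontal path the bijection is computed as follows. Take the vertical factorizations $W_i=Q_{i-1}T_{i-1,i}P_i$, where $Q_0$ and $P_n$ are empty. Then $(P_1Q_1,\dots,P_{n-1}Q_{n-1})$ is a factor sequence for the tableaux $T_{ij}$ with $j-i\ge2$. Send it recursively to $(U'_1,\dots,U'_{n-1})$. Factor $U'_i=P'_iQ'_i$ so that $(P'_i,Q'_i)\approx(P_i,Q_i)$, and put $W'_i=Q'_{i-1}T'_{i-1,i}P'_i$.

\section{Positivity for other quivers}
\label{sec_quiver}

Consider a quiver without oriented cycles. Number its vertices $1,\dots,n$ so that every arrow $j\to i$ has $j<i$. Fix vector spaces $E_i$ of dimension $e_i$. Put $M_i=\bigoplus_{j\to i}E_j$, with one summand for each arrow into $i$, and $m_i=\dim M_i$. The group $\mathbb G=\prod\GL(E_i)$ acts on $V=\bigoplus\Hom(M_i,E_i)$. A \emph{quiver cycle} is an irreducible closed $\mathbb G$-stable subvariety $\Omega\subset V$. Buch \cite{B4} defines its quiver coefficients by the unique, possibly infinite, expansion
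\begin{equation}\label{eq_coef}
[\cO_\Omega]=\sum_\mu c_\mu(\Omega)\prod_{i=1}^nG_{\mu_i}(E_i-M_i)
\end{equation}
in the completion of $K_{\mathbb G}(V)$. Here $G_\lambda$ is the stable Grothendieck polynomial, and $\mu_i$ has at most $e_i$ rows. Let $d$ be the codimension of $\Omega$, and put $|\mu|=\sum|\mu_i|$. The terms with $|\mu|=d$ give the equivariant cohomology class of $\Omega$ when each $G_\lambda$ is replaced by $s_\lambda$. Their coefficients generalize the numbers $c_\mu(r)$.

The sign statements of \cite[Conjecture 1.1]{B4} were proved for equioriented quivers of type A in \cite{KMS,B3,M}, and for type $\mathrm A_3$ in \cite{B4}. Finiteness was proved in \cite{B4} for cycles of Dynkin type with rational singularities. For a vertex $j$, let $\beta_j$ be the sum of the numbers $m_i$ over all oriented paths starting at $j$, where $i$ is the end of the path and the trivial path is included.

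\begin{thm}\label{thm_quiver}
Let $\Omega$ be a quiver cycle of codimension $d$.
\begin{itemize}
\item[(a)] Over any field, $c_\mu(\Omega)\ge0$ when $|\mu|=d$.
\item[(b)] If the field is $\C$ and $\Omega$ has rational singularities, then $(-1)^{|\mu|-d}c_\mu(\Omega)\ge0$ for all $\mu$.
\item[(c)] Under the hypotheses of \textup{(b)}, $c_\mu(\Omega)=0$ unless each $\mu_j$ has at most $\beta_j$ columns. In particular the sum \eqref{eq_coef} is finite.
\end{itemize}
\end{thm}

By \cite{BZ1,BZ2}, parts (b) and (c) apply to all complex orbit closures of types A and D, for any orientation. Our proofs of these two parts do not extend to positive characteristic.

We need the following properties of Grothendieck polynomials; see \cite{B2} and \cite[\S\S2--3]{B4}. For vector bundles $\cE$ and $\cF$, the class $G_\nu(\cE-\cF)$ depends only on $\cE-\cF$ modulo trivial bundles. It equals $\sum d^\nu_{\lambda\mu}G_\lambda(\cE)G_\mu(-\cF)$, for universal integers $d^\nu_{\lambda\mu}$ that vanish unless $\lambda,\mu\subset\nu$. We have $G_\mu(-\cF)=0$ if $\mu$ has more than $\rank\cF$ columns. If $\cE$ and $\cF$ have ranks $e$ and $k$, and $R$ is the rectangle with $e$ rows and $k$ columns, then the Koszul class of $\cF^\vee\otimes\cE$ is
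\begin{equation}\label{eq_koszul}
\sum_p(-1)^p\,[\textstyle\bigwedge^p(\cF\otimes\cE^\vee)]=G_R(\cE-\cF)=\displaystyle\sum_{\nu\subset R}D_\nu(\cE)\,G_\nu(-\cF),
\end{equation}
where $D_\nu=\sum_\lambda d^R_{\lambda\nu}G_\lambda$. The corresponding formula for the top Chern class is $\sum s_{\nu^c}(\cE)s_\nu(-\cF)$, where $\nu^c$ is the rotated complement of $\nu$ in $R$.

The next lemma rests on the Koszul resolution of the diagonal, as used by Kapranov \cite{Ka}.

\begin{lemma}\label{lem_diag}
Let $\cV$ be a bundle of rank $k+e$ on a smooth variety $X$. Let $\pi:\Gr\to X$ be its Grassmann bundle of $k$-planes, with universal sequence $0\to\cK\to\cV\to\cE\to0$. For $\mu,\nu\subset R$ we have
\[
\pi_*\bigl(G_\mu(-\cK)D_\nu(\cE)\bigr)=\delta_{\mu\nu}\qquad\text{and}\qquad\pi_*\bigl(s_\mu(-\cK)s_{\nu^c}(\cE)\bigr)=\delta_{\mu\nu}
\]
in $K(X)$ and in the Chow ring of $X$, respectively.
\end{lemma}
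\begin{proof}
The diagonal of $\Gr\times_X\Gr$ is the zero scheme of the natural map from $\cK$ on one factor to $\cE$ on the other, and it has the expected codimension. By \eqref{eq_koszul}, every $\alpha\in K(\Gr)$ therefore satisfies
\[
\alpha=\sum_{\nu\subset R}\pi^*\pi_*\bigl(\alpha\,D_\nu(\cE)\bigr)\,G_\nu(-\cK).
\]
So the $\binom{k+e}{e}$ classes $G_\nu(-\cK)$ generate $K(\Gr)$, which is a free $K(X)$-module of this rank. They are thus a basis, and the first identity follows by taking $\alpha=G_\mu(-\cK)$. The same argument works in the Chow ring.
\end{proof}

We apply this to the framed moduli space, or quiver flag variety, studied by Reineke \cite{R} and Craw \cite{C}. Fix $\mu$, and choose $N\ge\max e_i$ so large that each $\mu_i$ fits in the rectangle $R_i$ with $e_i$ rows and $k_i=N+m_i-e_i$ columns. Let $F_0$ be a point. On $F_{i-1}$ put $\cM_i=\bigoplus_{j\to i}\cE_j$ and $\cV_i=\cO^N\oplus\cM_i$. Let $F_i\to F_{i-1}$ be the Grassmann bundle of $k_i$-planes in $\cV_i$, with universal sequence
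\[
0\to\cK_i\to\cV_i\to\cE_i\to0.
\]
Put $F=F_n$. By induction on $i$, every $\cE_i$ is globally generated.

The bundle of frames of the $\cE_i$ is the open subset of $V\times\bigoplus E_i^{\oplus N}$ where each $E_i$ is spanned by the image of $M_i$ and the $N$ given vectors. Its projection to $V$ is smooth and surjective. The preimage of $\Omega$ descends to an irreducible subvariety $Z\subset F$ of codimension $d$, which has rational singularities if $\Omega$ does. Since $G_\lambda(\cE_i-\cM_i)=G_\lambda(-\cK_i)$, pulling back \eqref{eq_coef} gives
\[
[\cO_Z]=\sum_{\nu_i\subset R_i}c_\nu(\Omega)\prod_iG_{\nu_i}(-\cK_i)\in K(F).
\]
Multiply by $\prod D_{\mu_i}(\cE_i)$, and apply Lemma \ref{lem_diag} to $F_n\to F_{n-1}$, then to $F_{n-1}\to F_{n-2}$, and so on. This calculation and its analogue in the Chow ring give
\begin{align}
c_\mu(\Omega)&=\chi\Bigl(Z,\prod_iD_{\mu_i}(\cE_i)\Bigr),\label{eq_chi}\\
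c_\mu(\Omega)&=\int_Z\prod_is_{\mu_i^c}(\cE_i)\qquad\text{if }|\mu|=d.\label{eq_int}
\end{align}

\begin{proof}[Proof of Theorem \ref{thm_quiver}\textup{(a)}]
Over the algebraic closure $\Omega$ becomes a positive sum of quiver cycles, so we may assume that the field is algebraically closed. The $\cE_i$ are globally generated, so the integrand in \eqref{eq_int} is the pullback of a Schubert class under a map from $Z$ to a product of Grassmannians. By Kleiman's theorem \cite{Kl}, the preimage of a general translate of the Schubert variety is finite. The integral is therefore non-negative.
\end{proof}

For (b) we transfer $Z$ to a product of Grassmannians, where we can adapt the vanishing argument of Brion \cite{Br}.

\begin{proof}[Proof of Theorem \ref{thm_quiver}\textup{(b)}]
Put $W_i=\C^{N+m_i}$ and $\Pi=\prod\Gr(k_i,W_i)$, so that $\dim\Pi=\dim F$. Let $\cS_i$ be the tautological subbundles, and let $L$ be the product of the Pl\"ucker line bundles. The classes $\prod G_{\nu_i}(-\cS_i)$ form the Schubert basis of $K(\Pi)$. By \cite[\S8]{B2}, the coefficient indexed by $\mu$ in a class $\alpha$ is
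\begin{equation}\label{eq_dualbasis}
\chi\bigl(\Pi,\ \alpha\cdot[\cO_{\Pi_\mu}]\cdot L^{-1}\bigr),
\end{equation}
where $\Pi_\mu$ is the dual Schubert variety, of dimension $|\mu|$.

Define vector spaces recursively by $H_i=\C^N\oplus\bigoplus_{j\to i}H_j$. There are natural surjections $H_i\otimes\cO\to\cV_i\to\cE_i$, the first of which is defined on $F_{i-1}$. Let $\widetilde Z\to Z$ be a resolution of singularities. A tuple $s$ of linear maps $s_i:W_i\to H_i$ defines a section of $\bigoplus\cS_i^\vee\otimes\cE_i$ on $\widetilde Z\times\Pi$, and these sections generate the bundle. For general $s$ the zero scheme $\Gamma$ is therefore smooth of pure dimension $\dim Z$. Let $q:\Gamma\to\Pi$ be the projection. Since $Z$ has rational singularities, \eqref{eq_koszul} and \eqref{eq_chi} give
\begin{equation}\label{eq_transfer}
q_*[\cO_\Gamma]=\sum_{\nu_i\subset R_i}c_\nu(\Omega)\prod_iG_{\nu_i}(-\cS_i).
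\end{equation}

Call $(z,S)\in\Gamma$ \emph{good} if $z$ lies over the open set where $\widetilde Z\to Z$ is an isomorphism, and all the maps $W_i\to\cV_i(z)$ are bijective. The triples $(s,z,S)$ for which the section $s$ vanishes at $(z,S)$ form a vector bundle over $\widetilde Z\times\Pi$. Goodness is a non-empty open condition on this irreducible variety. Hence the good points are dense in $\Gamma$ for general $s$. At a good point, $\cK_i(z)$ is the image of $S_i$ in $\cV_i(z)$. So $S$ determines the images of $z$ in $F_1,F_2,\dots$ successively, and $q$ is injective on good points.

Choose a resolution $\widetilde\Pi_\mu$ of a general translate of $\Pi_\mu$ that is an isomorphism over the open cell. Put $Y=\Gamma\times_\Pi\widetilde\Pi_\mu$, with its map $f:Y\to\Pi$. By Kleiman's theorem, $Y$ is empty or smooth of pure dimension $|\mu|-d$. By the same theorem, the open set $Y^\circ$ of points lying over a good point and over the open cell is dense. The map $f$ is injective on $Y^\circ$, so $f^*L$ is nef and big on each component of $Y$.

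Schubert varieties have rational singularities, and the fiber product has the expected dimension, so $f_*[\cO_Y]=q_*[\cO_\Gamma]\cdot[\cO_{\Pi_\mu}]$. By \eqref{eq_dualbasis} and \eqref{eq_transfer} we get $c_\mu(\Omega)=\chi(Y,f^*L^{-1})$. The Kawamata--Viehweg theorem \cite[Theorem 4.3.1]{L} says that $\omega_Y\otimes f^*L$ has no higher cohomology. Serre duality then gives
\begin{equation}\label{eq_h0}
(-1)^{|\mu|-d}\,c_\mu(\Omega)=\dim H^0(Y,\omega_Y\otimes f^*L),
\end{equation}
which is non-negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_quiver}\textup{(c)}]
We keep the notation above, and assume that $\mu_j$ has more than $\beta_j$ columns. We will find a rational curve of $f^*L$-degree one through every point of $Y^\circ$.

The spaces $H_i$ form a representation $H$ of the quiver, in which the arrows act as inclusions of summands. A point of $Z$ is given by some $\phi\in\Omega$ and a surjective homomorphism $h:H\to(E,\phi)$. Since $s$ is general, the composition $W_i\to H_i\to\C^N$ is surjective. Let $A_i$ be its kernel, of dimension $m_i$, and choose a complement $B_i$. By induction on $i$,
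\[
H_i=\bigoplus_{p}\ p\,s_l(B_l),
\]
where $p$ runs through the oriented paths ending at $i$, and $l$ is the start of $p$. A homomorphism out of $H$ can thus be prescribed arbitrarily on the spaces $s_l(B_l)$.

Each non-trivial path from $j$ to a vertex $i$ gives a projection $H_i\to B_j$. Let $U\subset W_j$ be the sum of $A_j$ and the images of the spaces $s_i(A_i)$ under all these projections. Then $\dim U\le\beta_j$. Given $\phi$ and a linear map $\eta:W_j\to E_j$ that vanishes on $U$, define a homomorphism $h':H\to(E,\phi)$ by requiring that $h'_js_j=\eta$ on $B_j$, and $h'_ls_l=0$ on $B_l$ for $l\ne j$. By the choice of $U$, each $h'_is_i$ vanishes on $A_i$. Therefore
\begin{equation}\label{eq_deform}
h'_js_j=\eta\qquad\text{and}\qquad h'_is_i=0\quad\text{for }i\ne j.
\end{equation}

Let $y\in Y^\circ$ lie over $(z,S)$, and represent $z$ by $(\phi,h)$. Then $S_i=\ker(h_is_i)$. The subspace $S_j$ lies in a Schubert cell. In a suitable basis, this cell consists of the kernels of echelon matrices whose rows have as many free entries as the rows of $\mu_j$ have boxes. One row has more than $\dim U$ free entries. So there is a map $\eta\ne0$ that is supported on these entries and vanishes on $U$. The subspaces $\ker(h_js_j+t\eta)$ stay in the cell, and they trace out a line in the Pl\"ucker embedding, since $\eta$ has rank one.

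By \eqref{eq_deform}, the points $(\phi,h+th')$ lift this line to $Y$ on a Zariski neighborhood of $t=0$, with the other $S_i$ fixed. As $Y$ is projective, we obtain a map $\mathbb P^1\to Y$ through $y$ on which $f^*L$ has degree one.

A rational curve through a very general point of a smooth complex projective variety is free \cite[II.3.11]{Ko}, so the canonical bundle has degree at most $-2$ on it. For very general $y$, then, $\omega_Y\otimes f^*L$ has negative degree on our curve, and every section vanishes at $y$. Hence all sections are zero, and \eqref{eq_h0} gives $c_\mu(\Omega)=0$.
\end{proof}

Conjecture 1.1(a) of \cite{B4} predicts finiteness for every quiver cycle. Our last example disproves this, so the hypothesis on singularities in (c) cannot be omitted.

\begin{example}\label{ex_quartic}
Take three arrows from $1$ to $2$, with $e_1=e_2=1$. Then $\mathbb G$ acts on $V=\C^3$ by scalars, and the cone $\Omega$ over a smooth plane quartic is a quiver cycle. With $v=[E_1^\vee]$ and $u=[E_2^\vee]$ we have
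\[
[\cO_\Omega]=1-u^4v^{-4}\qquad\text{and}\qquad G_{(p)}(E_1)=(1-v)^p.
\]
The class $G_{(m)}(E_2-M_2)$ is a polynomial in $u$ of degree at most $m$. For $m\ge3$ it equals $(1-uv^{-1})^3(1-u)^{m-3}$, by the factorization formula \cite[Corollary 6.3]{B2}. If \eqref{eq_coef} were finite, we could write
\[
1-u^4v^{-4}=\sum_m g_m(v)\,G_{(m)}(E_2-M_2)
\]
as a finite sum with polynomials $g_m$. Comparing degrees in $u$ shows that $g_m=0$ for $m>4$. The coefficient of $u^4$ then gives $g_4=-v^{-1}$, which is not a polynomial. So $\Omega$ has infinitely many non-zero quiver coefficients.
\end{example}

\end{document}
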